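\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ts}{\mathcal{T}}
\newcommand{\tb}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Complemented subspaces of weak Hilbert spaces]
{Complemented subspaces of weak Hilbert spaces and unconditional bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weak Hilbert space of type $2$ with a $1$-unconditional basis which has a complemented subspace without an unconditional basis. This subspace is not even isomorphic to a Banach lattice. The norm of the projection can be arbitrarily close to $1$, and the distance from the $d$-dimensional subspaces of the ambient space to $\ell^2_d$ can grow arbitrarily slowly. In particular, a separable weak Hilbert space with local unconditional structure need not have an unconditional basis.
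\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $E$ be a Banach space over the field $\K$ of real or complex numbers. A basis $\{e_k\}_{k=1}^\infty$ of $E$ is called $\kappa$-unconditional if
\[
\Big\|\sum_k \lambda_k c_k e_k\Big\|\le \kappa\Big\|\sum_k c_k e_k\Big\|
\]
for all finite sums and all scalars with $|\lambda_k|\le1$. If $P$ is a bounded projection on such a space, then every $y\in P(E)$ has the unconditionally convergent expansion $y=\sum_k e_k^*(y)Pe_k$. Thus $P(E)$ has an unconditional Schauder frame, and it has local unconditional structure in the sense of Gordon and Lewis.

Whether $P(E)$ must have an unconditional basis is a classical problem, see \cite[Section 1.d]{LT77}. Its lattice version asks whether a complemented subspace of a Banach lattice is isomorphic to a Banach lattice \cite{CKT87}. A non-separable counterexample to the latter was found in \cite{HMST23}, and the survey \cite{HT25} lists the separable case as open. We also recall a 2026 announcement by A.~Acuaviva of a superreflexive counterexample with a projection of norm close to $1$. We could not verify this reference and do not use it, but we claim no priority for the problems in their unrestricted form.

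\subsection{}
Our subject is the same problem in spaces that are very close to a Hilbert space, where the answer is trivially positive. Following Pisier \cite{Pis88}, we call $E$ a \emph{weak Hilbert space} if there are $c,C>0$ such that every finite-dimensional subspace $G\subset E$ contains a subspace of dimension at least $c\dim G$ which is $C$-Euclidean (that is, $C$-isomorphic to a Hilbert space) and $C$-complemented in $E$. The basic example is the $2$-convexified Tsirelson space, see \cite{Joh80, CS89}.

Unconditional structure in these spaces is quite rigid. Nielsen and Tomczak-Jaegermann \cite{NT92} proved that every subspace of a quotient of a separable weak Hilbert lattice has a basis. Weak Hilbert spaces without an unconditional basis were first constructed by Komorowski \cite{Kom94}, and another example is due to Su\'arez de la Fuente \cite{Sua20}. These examples are unconditional sums of two-dimensional spaces. Casazza and Kalton \cite{CK96} showed that such a sum has an unconditional basis as soon as it has local unconditional structure, so they are not complemented in any Banach lattice.

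We show that both problems above have a negative answer within the class of weak Hilbert spaces, even under the additional assumption of type $2$.

\begin{thm}\label{thm:main}
There exists a weak Hilbert space of type $2$ with an unconditional basis which contains a complemented subspace not isomorphic to any Banach lattice.
\end{thm}

We will deduce it from a quantitative statement.

\begin{thm}\label{thm:quant}
Let $\eps>0$ and let $\phi:\mathbb N\to[1,\infty)$ be non-decreasing and unbounded. There exist a weak Hilbert space $E$ of type $2$ with a $1$-unconditional basis and a projection $P$ on $E$ of infinite rank such that
\begin{enumerate}
\item[(a)] every $d$-dimensional subspace of $E$ is $C\phi(d)$-Euclidean, where $C$ is an absolute constant;
\item[(b)] $\|P\|\le1+\eps$;
\item[(c)] the space $Y=P(E)$ has no unconditional basis.
\end{enumerate}
\end{thm}

To obtain Theorem~\ref{thm:main}, suppose that $Y$ is isomorphic to a Banach lattice $L$. Weak Hilbert spaces are reflexive, so $L$ is order continuous and is the direct sum of an atomic band and a non-atomic band. The atoms form an unconditional basis of the first band. A non-atomic separable Banach lattice which is a weak Hilbert space is isomorphic to $L^2(0,1)$, by a theorem of Nielsen \cite{Nie92} (in the complex case we apply it to the real part). Hence $L$ has an unconditional basis, which contradicts (c).

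The proof of Theorem~\ref{thm:quant} starts from a Littlewood--Paley decomposition by analytic functions. It gives a projection which is bounded on a chain of weighted $\ell^2$ spaces, and the induced norms on its range have a splitting property which is incompatible with unconditionality. We then use Tsirelson's space to merge the chain into a single norm, in such a way that any unconditional basis has to respect every norm of the chain asymptotically.

Several ingredients have well-known origins. The weights are those of Babenko's conditional basis \cite{Bab48}, and analytic partitions of unity appear, for instance, in \cite{Bou84}. The norm of $E$ is of Calder\'on--Lozanovskii type \cite{Cal64, Loz73}, and the weak Hilbert property is checked by Johnson's argument \cite{Joh80}. Our use of the logarithm of the ratio of two factors comes from Kalton's theory of centralizers \cite{Kal92}. The last step is close in spirit to the study of twisted sums with unconditional bases in \cite{CK96, Kal03}.

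\section{Preliminaries and the finite-dimensional model}

\subsection{}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The constant $C$ may depend only on $\eps$ and on the exponent $\alpha$ below, which will itself be determined by $\eps$.

Let $\Ts$ be Tsirelson's space in the form given by Figiel and Johnson. Its unit vector basis $\{\tb_n\}_{n=1}^\infty$ is normalized and $1$-unconditional, and $\Ts$ contains no copy of $\ell^1$. We need two more facts, which are proved in \cite{CO83} and \cite{CJT84} respectively; see also \cite[Chapters V and II]{CS89}.

\begin{lem}\label{lem:T}
The following estimates hold in $\Ts$ with absolute constants.
\begin{enumerate}
\item[(a)] If $\rho_1,\dots,\rho_p$ have pairwise disjoint supports contained in $[p,\infty)$, then $\sum_l\|\rho_l\|\lesssim\|\sum_l\rho_l\|$.
\item[(b)] If $0=n_0<n_1<\dots$ and $\rho_l$ is supported in $(n_{l-1},n_l]$, then
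$\|\sum_l\rho_l\|\approx\big\|\sum_l\|\rho_l\|\,\tb_{n_l}\big\|$ for all finite sums.
\end{enumerate}
\end{lem}

\subsection{}\label{sub:lattice}
For every $d$ there is an integer $\nu(d)$ such that any $d$-dimensional subspace of a space with a $1$-unconditional basis is $2$-isomorphic to a subspace of the span of at most $\nu(d)$ disjointly supported vectors of that space, see \cite[Chapter V]{CS89}. (Take an Auerbach basis $v_1,\dots,v_d$, put $v=\sum_j|v_j|$ and round the ratios $v_j/v$ to a fine grid.)

We will also use the fact that a $2$-convex Banach lattice which does not contain the spaces $\ell^\infty_d$ uniformly has type $2$ \cite[Section 1.f]{LT79}. By Maurey's extension theorem \cite{Mau74}, the $C$-Euclidean subspaces of a space of type $2$ are uniformly complemented.

\subsection{}
Let $0<\alpha<1$. For a sequence $f$ on $\Z$ put $\widehat f(z)=\sum_m f(m)z^m$ and
\[
|f|_+^2=\int_{|z|=1}|\widehat f(z)|^2\,|1-z|^{-\alpha},\qquad
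|f|_-^2=\int_{|z|=1}|\widehat f(z)|^2\,|1-z|^{\alpha},
\]
where the integrals are taken with respect to the normalized arc length. The Riesz projection is bounded on both weighted spaces \cite{Bab48}. Hence
\begin{equation}\label{eq:riesz}
|f\one_I|_\pm\lesssim|f|_\pm\quad\text{for every interval } I\subset\Z .
\end{equation}
The chain of norms mentioned in the introduction is
\[
N_r(f)=|f\one_{\le r}|_+ + |f\one_{>r}|_-,\qquad r\in\Z .
\]

\begin{lem}\label{lem:N}
For finitely supported $f$ and $r,r'\in\Z$ we have
\begin{gather}
|f|_-\lesssim N_r(f)\lesssim|f|_+,\qquad N_r(f\one_{>r})\lesssim|f|_-,\label{eq:N1}\\
N_r(f)\lesssim N_{r'}(f)+|r-r'|\,|f|_- .\label{eq:N2}
\end{gather}
If $T\ge1$ is an integer and $f_T=\one_{[1,T]}$, then
\begin{equation}\label{eq:N3}
N_T(f_T)\gtrsim T^{\alpha/2}N_0(f_T).
\end{equation}
\end{lem}

\begin{proof}
Since $|1-z|\le2$, we have $|f|_-\lesssim\|f\|_{\ell^2}\lesssim|f|_+$. Together with \eqref{eq:riesz} this gives \eqref{eq:N1}. The function $|1-z|^{-\alpha}$ is integrable, so $|\one_{\{m\}}|_+\lesssim1$ and, by the Cauchy--Schwarz inequality, $|f(m)|\lesssim|f|_-$. The sequences $f\one_{\le r}$ and $f\one_{\le r'}$ differ in at most $|r-r'|$ places, and \eqref{eq:N2} follows. Finally, $N_0(f_T)=|f_T|_-\lesssim T^{1/2}$, while $N_T(f_T)=|f_T|_+\gtrsim T^{(1+\alpha)/2}$ because $|\widehat{f_T}(e^{i\theta})|\ge T/2$ for $|\theta|\le1/T$.
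\end{proof}

\subsection{}
For a positive weight $w$ on a set $\Omega$ we write $\|x\|_w^2=\sum_{\omega}w(\omega)|x(\omega)|^2$. We regard $\K^n$ as the space of sequences supported in $\{1,\dots,n\}$. The next theorem realizes all the norms $N_r$ on the range of one projection.

\begin{thm}\label{thm:model}
For every $\eps>0$ there is $\alpha\in(0,1)$ for which the following holds. For each $n$ there exist a finite set $\Omega$, positive weights $w_r$ $(r\in\Z)$ on $\Omega$, only finitely many of which are distinct, a linear embedding $U:\K^n\to\K^\Omega$ and a projection $P_n$ of $\K^\Omega$ onto $U(\K^n)$ such that
\begin{equation}\label{eq:model}
\|P_nx\|_{w_r}\le(1+\eps)\|x\|_{w_r},\qquad \|Uf\|_{w_r}\approx N_r(f)
\end{equation}
for all $r\in\Z$, $x\in\K^\Omega$ and $f\in\K^n$.
\end{thm}

\subsection{Remarks}

1. Theorem~\ref{thm:quant} is sharp in several directions. If $\phi$ were bounded, or if $E$ also had cotype $2$, then $E$ would be isomorphic to a Hilbert space \cite{Kwa72}. For complex scalars one cannot take $\eps=0$, because the range of a contractive projection on a space with a $1$-unconditional basis has such a basis too \cite{KW76}.

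2. Passing to $E^*$ and $P^*$, we get a version of Theorem~\ref{thm:main} with cotype $2$ in place of type $2$.

3. The space $Y$ will be a $1$-unconditional sum of finite-dimensional Hilbert spaces. By the theorem of Casazza and Kalton quoted above, their dimensions cannot be bounded.

\medskip

Theorem~\ref{thm:model} is proved in Section~\ref{sec:model}. Sections~\ref{sec:space} and~\ref{sec:nobasis} derive Theorem~\ref{thm:quant} from it.

\section{The proof of Theorem~\ref{thm:model}}\label{sec:model}

\subsection{}
Choose $\delta\in(0,1/2)$ so that the number $\gamma=\pi\delta/2$ satisfies $1/\cos\gamma<1+\eps$. In the unit disc put
\[
\zeta=(1-z)^\delta,\qquad \chi_j=\frac{2^j\zeta}{1+2^j\zeta}\quad(j\ge0),
\]
and
\[
\Delta_0=\chi_0,\qquad
\Delta_j=\chi_j-\chi_{j-1}=\frac{2^{j-1}\zeta}{(1+2^{j-1}\zeta)(1+2^j\zeta)}\quad(j\ge1).
\]
We have $|\zeta|\le2$ and $|\arg\zeta|\le\gamma$. The argument of $1+2^j\zeta$ lies between $0$ and $\arg\zeta$, so $|\arg\Delta_j|\le\gamma$. Also, $|\Delta_j|$ is comparable to $\min(2^j|\zeta|,2^{-j}|\zeta|^{-1})$. At every point $z\ne1$ of the unit circle $\sum_j\Delta_j=1$, and therefore
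\begin{equation}\label{eq:LP}
\sum_{j\ge0}|\Delta_j|\le\frac1{\cos\gamma},\qquad
\sum_{j\ge0}2^{js}|\Delta_j|\approx|1-z|^{-s\delta}\quad(|s|\le1/2),
\end{equation}
with absolute constants.

The principal square root of $\Delta_j$ is a bounded analytic function with real Taylor coefficients. Let $\psi_j$ be the sequence of these coefficients. For a sequence $f$ on $\Z$ and an array $x=(x_j(m))_{j\ge0,\,m\in\Z}$ put
\[
\cU f=(\psi_j*f)_{j\ge0},\qquad \cV x=\sum_{j\ge0}\psi_j*x_j .
\]
Both operators are \emph{triangular}: the output at $m$ depends only on the input at the points $m'\le m$.

Let $\|x\|_{[s]}^2=\sum_{j,m}2^{js}|x_j(m)|^2$. Take $0<s\le1/2$ and $\alpha=s\delta$. Plancherel's theorem, the Cauchy--Schwarz inequality in $j$ and \eqref{eq:LP} give, again with absolute constants,
\begin{equation}\label{eq:UV}
\|\cU f\|_{[\pm s]}\lesssim|f|_\pm,\qquad |\cV x|_\pm\lesssim\|x\|_{[\pm s]} .
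\end{equation}
In the same way, $\|\cU\cV x\|_{[0]}\le\|x\|_{[0]}/\cos\gamma$.

\subsection{}
Define the weights
\[
w_r(j,m)=
\begin{cases}
2^{js},& m\le r,\\
2^{-js},& m>r.
\end{cases}
\]
Then $\|x\|_{[-s]}\le\|x\|_{w_r}\le\|x\|_{[s]}$. Write $x=x'+x''$, where $x'$ is supported in $\{m\le r\}$ and $x''$ in $\{m>r\}$. By triangularity $\cU\cV x''$ is supported in $\{m>r\}$, so \eqref{eq:UV} yields
\[
\|\cU\cV x\|_{w_r}\le\|\cU\cV x'\|_{[s]}+\|\cU\cV x''\|_{[-s]}\le C_0\|x\|_{w_r}
\]
with an absolute constant $C_0$. We now interpolate, by the Stein--Weiss theorem on change of weights, between this estimate for $s=1/2$ and the unweighted estimate. For $0<s<1/2$ we get
\begin{equation}\label{eq:near1}
\|\cU\cV x\|_{w_r}\le(\cos\gamma)^{2s-1}C_0^{2s}\,\|x\|_{w_r}.
\end{equation}
Fix $s$ so small that the constant in \eqref{eq:near1} is strictly less than $1+\eps$. This also fixes $\alpha$.

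\subsection{}
Let $\Omega=\{0,\dots,J\}\times\{1,\dots,n\}$, where $J$ will be large in terms of $n$. For $f\in\K^n$ and $x\in\K^\Omega$ put
\[
Uf=\one_\Omega\,\cU f,\qquad Vx=\one_{[1,n]}\cV x .
\]
By triangularity, $UVx=\one_\Omega\,\cU\cV x$, and $R=VU$ is the triangular $n\times n$ Toeplitz matrix with symbol $\sum_{j\le J}\Delta_j=\chi_J$. Since $\chi_J\to1$ locally uniformly in the disc, $R\to I$ as $J\to\infty$. Thus for large $J$ the operator $P_n=UR^{-1}V$ is a projection onto $U(\K^n)$.

By \eqref{eq:UV}, the norms of $U:\ell^2_n\to\ell^2(w_r)$ and $V:\ell^2(w_r)\to\ell^2_n$ have bounds which do not depend on $J$ and $r$. Hence $P_n-UV=U(R^{-1}-I)V$ tends to zero on $\ell^2(w_r)$ uniformly in $r$. In view of \eqref{eq:near1}, the first estimate in \eqref{eq:model} holds for large $J$.

For the second estimate, triangularity and \eqref{eq:UV} give
\[
\|Uf\|_{w_r}\le\|\cU(f\one_{\le r})\|_{[s]}+\|\cU(f\one_{>r})\|_{[-s]}\lesssim N_r(f).
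\]
Conversely, let $x=Uf$ and write $x=x'+x''$ as before. The sequences $\cV x$ and $\cV x'$ coincide on $\{m\le r\}$. Therefore, by \eqref{eq:riesz} and \eqref{eq:UV},
\[
N_r(Rf)=N_r(Vx)\lesssim|\cV x'|_++|\cV x|_-\lesssim\|x\|_{w_r}.
\]
There are only finitely many distinct norms $N_r$ on $\K^n$, so for large $J$ we have $N_r(f)\le2N_r(Rf)$ for all $r$ and $f$. This proves Theorem~\ref{thm:model}.

\section{The construction of the space and the projection}\label{sec:space}

\subsection{}
For each $i\ge1$ apply Theorem~\ref{thm:model} with $n=i$. Denote the resulting set by $\Omega_i$ and the range of $P_i$ by $F_i$. We identify $F_i$ with $\K^i$ by means of $U$, so that $N_r(f)$, $|f|_\pm$ and $f\one_{\le r}\in F_i$ make sense for $f\in F_i$. The dependence of the weights on $i$ is suppressed.

For $a,b>0$ and $x\in\K^{\Omega_i}$ put
\[
\varphi_\omega(a,b)=\sum_{r\in\Z}\frac{\min(2^{-r}a,2^rb)}{w_r(\omega)},\qquad
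q(x;a,b)=\sum_{\omega\in\Omega_i}\frac{|x(\omega)|^2}{\varphi_\omega(a,b)} .
\]
Each $\varphi_\omega$ is concave, homogeneous of degree one and non-decreasing in both variables. Hence $q$ is jointly convex in $(x,a,b)$, and
\begin{equation}\label{eq:mono}
q(x;a,b)\le\max\Big(\frac{a'}a,\frac{b'}b\Big)\,q(x;a',b').
\end{equation}
Let $\tau(a,b)=\lfloor\frac12\log_2(a/b)\rfloor$.

\begin{lem}\label{lem:q}
For $x\in\K^{\Omega_i}$ and $f\in F_i$ we have
\[
q(P_ix;a,b)\le(1+\eps)^2q(x;a,b),\qquad
q(f;a,b)\approx\frac{N_{\tau(a,b)}(f)^2}{\sqrt{ab}} .
\]
\end{lem}

\begin{proof}
Put $\tau=\tau(a,b)$ and $\theta_r=\min(2^{-r}a,2^rb)$, so that $\theta_r\approx2^{-|r-\tau|}\sqrt{ab}$. The Cauchy--Schwarz inequality, applied in each coordinate, shows that
\[
q(x;a,b)=\min\Big\{\sum_r\theta_r^{-1}\|x^r\|_{w_r}^2:\ x=\sum_rx^r\Big\}.
\]
The first assertion follows by applying $P_i$ to an optimal decomposition. The upper bound for $q(f;a,b)$ follows by taking the single term $x^\tau=f$. For the lower bound, let $f=\sum_rx^r$ be optimal. Then $f=\sum_rP_ix^r$, and \eqref{eq:N1}, \eqref{eq:N2} and \eqref{eq:model} give
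\[
N_\tau(f)\le\sum_rN_\tau(P_ix^r)\lesssim\sum_r(1+|r-\tau|)\|x^r\|_{w_r}
\lesssim(ab)^{1/4}q(f;a,b)^{1/2}.\qedhere
\]
\end{proof}

\subsection{}
Choose integers $0=d_0<d_1<\dots$ and $p_1<p_2<\dots$ such that for $i\ge1$
\begin{equation}\label{eq:growth}
d_i\ge2\sum_{l\le i}|\Omega_l|,\qquad\phi(d_i)\ge i+1,\qquad p_i\ge\nu(d_i).
\end{equation}
For finitely supported non-negative sequences $a=(a_i)$, $b=(b_i)$ and an integer $t\ge0$ put
\[
\|a\|_Z=\Big\|\sum_ia_i\tb_{p_i}\Big\|_\Ts,\qquad
c_t(a,b)=\max\big(2^{-t}\|a\|_Z,\ 2^t\|b\|_{\ell^1}\big).
\]
Consider finitely supported sequences $x=(x_i)_{i\ge1}$ with $x_i\in\K^{\Omega_i}$; we refer to $\K^{\Omega_i}$ as the $i$-th \emph{fibre}. A pair $(a,b)$ is \emph{admissible} for $x$ if $a_i,b_i>0$ and $q(x_i;a_i,b_i)\le1$ whenever $x_i\ne0$. We may always assume that $a_i=b_i=0$ for the other indices. Define
\[
\|x\|_t^2=\inf\{c_t(a,b):\ (a,b)\text{ is admissible for }x\}.
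\]
This quantity is monotone in the moduli of the coordinates of $x$. The homogeneity and joint convexity of $q$ show that $\|\cdot\|_t$ is a seminorm. On a single fibre it is a Hilbert norm:
\begin{equation}\label{eq:fibre}
\|x\|_t^2=q(x;2^t,2^{-t}).
\end{equation}
Hence $\|\cdot\|_t$ is a norm. It is also clear that
\begin{equation}\label{eq:lip}
\|x\|_t\le2^{|t-t'|/2}\|x\|_{t'} .
\end{equation}

Let $E$ be the completion with respect to $\|\cdot\|_0$. Its coordinate vectors form a $1$-unconditional basis, and all the norms $\|\cdot\|_t$ extend to equivalent norms on $E$. By Lemma~\ref{lem:q}, the formula $Px=(P_ix_i)_{i\ge1}$ defines a projection on $E$ of norm at most $1+\eps$. Its range is
\[
Y=\{x\in E:\ x_i\in F_i\text{ for all }i\}.
\]
We denote by $Q_i$ the projection onto the first $i$ fibres ($Q_0=0$). It commutes with $P$.

\subsection{}
The geometry of $E$ is described by the next lemma.

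\begin{lem}\label{lem:euclid}
For every $t$ the norm $\|\cdot\|_t$ is $2$-convex with constant $\sqrt2$. Every subspace of $\ker Q_{i-1}$ of dimension at most $d_i$ is $C$-Euclidean in this norm, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $x^1,\dots,x^p$ be finitely supported and let $x=(\sum_l|x^l|^2)^{1/2}$ coordinatewise. Take pairs $(a^l,b^l)$ admissible for $x^l$, and let $(a,b)$ be their sum. By \eqref{eq:mono}, whenever $x_j\ne0$,
\[
q(x_j;a_j,b_j)=\sum_lq(x_j^l;a_j,b_j)\le\sum_l\Big(\frac{a_j^l}{a_j}+\frac{b_j^l}{b_j}\Big)=2 .
\]
Thus $(2a,2b)$ is admissible for $x$, and $\|x\|_t^2\le2\sum_l\|x^l\|_t^2$.

Now assume that $p\le p_i$ and that all $x^l$ lie in $\ker Q_{i-1}$. Let $(a,b)$ be any pair admissible for $x$. Put $\lambda^l_j=q(x^l_j;a_j,b_j)$ if $x_j\ne0$, and $\lambda_j^l=0$ otherwise. Then $\sum_l\lambda^l_j\le1$, and the pair $(\lambda^la,\lambda^lb)$ is admissible for $x^l$. We claim that
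\[
\sum_l\|\lambda^la\|_Z\lesssim\|a\|_Z .
\]
Indeed, the left-hand side is a convex function of $(\lambda^l_j)$ on a finite product of simplices. At an extreme point the sequences $\lambda^l$ are indicators of disjoint sets, and Lemma~\ref{lem:T}(a) applies. Since also $\sum_l\|\lambda^lb\|_{\ell^1}\le\|b\|_{\ell^1}$, we get $\sum_l\|x^l\|_t^2\lesssim\|x\|_t^2$ with an absolute constant.

Consequently, the span of at most $p_i$ disjointly supported vectors in $\ker Q_{i-1}$ is uniformly Euclidean. As $p_i\ge\nu(d_i)$, the lemma follows from Subsection~\ref{sub:lattice}.
\end{proof}

Let $G\subset E$ have dimension $d$, where $d_{i-1}<d\le d_i$. Then $G$ lies in the sum of the first $i-1$ fibres and the $C$-Euclidean space $(I-Q_{i-1})G$. These $i$ summands have disjoint supports, so $G$ is $Ci$-Euclidean. By \eqref{eq:growth} we have $i\le\phi(d)$, which proves part (a) of Theorem~\ref{thm:quant}.

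Moreover, $G\cap\ker Q_{i-1}$ is $C$-Euclidean and has dimension at least $d/2$, by \eqref{eq:growth}. Since $\ell^\infty_d$ has no uniformly Euclidean subspaces of proportional dimension, $E$ does not contain these spaces uniformly. By Subsection~\ref{sub:lattice}, $E$ has type $2$ and the subspaces $G\cap\ker Q_{i-1}$ are uniformly complemented. Thus $E$ is a weak Hilbert space; in particular, it is reflexive. Only part (c) of Theorem~\ref{thm:quant} remains to be proved.

\section{Relation between the norms $\|\cdot\|_t$ and unconditional bases}\label{sec:nobasis}

\subsection{}
We begin with the splitting property, which holds in $Y$ and distinguishes it from $E$.

\begin{lem}\label{lem:split}
Let $0\le t\le T$. Every finitely supported $y\in Y$ can be written as $y=g+h$, where $g,h\in Y$ vanish on all fibres on which $y$ vanishes and
\[
\|g\|_T\lesssim\|y\|_t,\qquad\|h\|_t\lesssim\|y\|_0 .
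\]
The constants do not depend on $t$ and $T$.
\end{lem}

\begin{proof}
If $\|y\|_t\le\|y\|_0$, take $g=0$. Otherwise choose pairs $(a^0,b^0)$ and $(a^1,b^1)$ admissible for $y$ with $c_0(a^0,b^0)\le2\|y\|_0^2$ and $c_t(a^1,b^1)\le2\|y\|_t^2$. Put
\[
(a,b)=(2^ta^0,2^{-t}b^0),\qquad(A,B)=(a+a^1,b+b^1).
\]
Then $c_t(a,b)\le2\|y\|_0^2$ and $c_t(A,B)\le4\|y\|_t^2$, and $(A,B)$ is admissible for $y$.

For each $i$ with $y_i\ne0$ let $\tau_i=\tau(a_i,b_i)$ and $\sigma_i=\tau(A_i,B_i)$. Since $a_ib_i=a_i^0b_i^0$, Lemma~\ref{lem:q} and \eqref{eq:N1} give
\begin{equation}\label{eq:two}
|y_i|_-^2\lesssim\sqrt{a_ib_i},\qquad N_{\sigma_i}(y_i)^2\lesssim\sqrt{A_iB_i}.
\end{equation}
Define $g_i=y_i\one_{\le\tau_i}$ and $h_i=y_i\one_{>\tau_i}$. By \eqref{eq:N1} we have $N_{\tau_i}(h_i)\lesssim|y_i|_-$. Hence $q(h_i;a_i,b_i)\lesssim1$, and $\|h\|_t^2\lesssim c_t(a,b)\lesssim\|y\|_0^2$.

To estimate $g$, note that the inequalities $a_i\le A_i$ and $b_i\le B_i$ imply
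\[
2^{|\tau_i-\sigma_i|}\sqrt{a_ib_i}\le2\max\Big(\frac{a_i}{A_i},\frac{b_i}{B_i}\Big)\sqrt{A_iB_i}\le2\sqrt{A_iB_i}.
\]
Therefore, by \eqref{eq:N2} and \eqref{eq:two},
\[
|g_i|_+^2\le N_{\tau_i}(y_i)^2\lesssim N_{\sigma_i}(y_i)^2+|\tau_i-\sigma_i|^2\sqrt{a_ib_i}\lesssim\sqrt{A_iB_i}.
\]
The norm $|\cdot|_+$ dominates every $N_r$, so $q(g_i;2^{T-t}A_i,2^{t-T}B_i)\lesssim1$ by Lemma~\ref{lem:q}. It follows that
\[
\|g\|_T^2\lesssim c_T(2^{T-t}A,2^{t-T}B)=c_t(A,B)\lesssim\|y\|_t^2.\qedhere
\]
\end{proof}

\subsection{}
Next we show that $\|\cdot\|_t$ can be recovered from $\|\cdot\|_0$ by taking suitable linear combinations.

\begin{lem}\label{lem:recover}
Let $t\ge0$ and let $J_1<J_2<\dots$ be an infinite sequence of successive finite intervals of positive integers. There exist $L$ and $\xi_1,\dots,\xi_L\in[0,2^{t/2}]$ such that
\[
\min_{l\le L}\|x^l\|_t\lesssim\Big\|\sum_{l\le L}\xi_lx^l\Big\|_0\lesssim\max_{l\le L}\|x^l\|_t
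\]
whenever each $x^l\in E$ is supported on the fibres indexed by $J_l$. The constants are absolute.
\end{lem}

\begin{proof}
Put $n_l=p_{\max J_l}$ and
\[
\Lambda_L=\max\Big\{\sum_{l\le L}\beta_l:\ \beta_l\ge0,\ \Big\|\sum_{l\le L}\beta_l\tb_{n_l}\Big\|_\Ts\le1\Big\}.
\]
We have $\Lambda_1=1$ and $\Lambda_{L+1}\le\Lambda_L+1$. These numbers are unbounded because $\Ts$ does not contain $\ell^1$. Choose $L$ with $4^t\le\Lambda_L\le2\cdot4^t$. Normalizing a maximizer, we find $\beta_l\ge0$ such that $\sum_l\beta_l=1$ and $\|\sum_l\beta_l\tb_{n_l}\|_\Ts\le4^{-t}$. Let $\xi_l^2=2^t\beta_l$ and $x=\sum_l\xi_lx^l$.

Suppose that $\|x^l\|_t<1$ for all $l$. Take admissible pairs $(a^l,b^l)$ supported in $J_l$ with $\|a^l\|_Z\le2^t$ and $\|b^l\|_{\ell^1}\le2^{-t}$. The pair $(a,b)=\sum_l\xi_l^2(a^l,b^l)$ is admissible for $x$. It satisfies $\|b\|_{\ell^1}\le1$ and, by Lemma~\ref{lem:T}(b), $\|a\|_Z\lesssim1$. This gives the upper bound.

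Now let $(a,b)$ be any pair admissible for $x$. Its restriction to $J_l$ is admissible for $\xi_lx^l$. Using Lemma~\ref{lem:T}(b) and the definition of $\Lambda_L$, we obtain
\begin{align*}
2^t\min_l\|x^l\|_t^2\le\sum_l\xi_l^2\|x^l\|_t^2
&\le2^{-t}\sum_l\|a\one_{J_l}\|_Z+2^t\|b\|_{\ell^1}\\
&\lesssim2^{-t}\Lambda_L\|a\|_Z+2^t\|b\|_{\ell^1}\lesssim2^tc_0(a,b).
\end{align*}
This gives the lower bound.
\end{proof}

\subsection{}
Assume from now on that $Y$ has a $\kappa$-unconditional basis $\{e_k\}_{k=1}^\infty$. Let $W_k$ be the linear span of $\{e_j:j\ge k\}$. We write $v\preceq u$ if $|e_j^*(v)|\le|e_j^*(u)|$ for all $j$. A \emph{piece} of $u$ is a vector $\sum_{j\in A}e_j^*(u)e_j$, and in the rest of the paper disjointness refers to the basis $\{e_k\}$.

Since $Y$ is reflexive, a bounded sequence in $Y$ is weakly null if its $k$-th term lies in $W_k$, and also if its $i$-th term lies in $\ker Q_i$. Consequently, for every operator $S$ of finite rank on $Y$,
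\begin{equation}\label{eq:far}
\lim_{k\to\infty}\|S|_{W_k}\|=0,\qquad\lim_{i\to\infty}\|S|_{Y\cap\ker Q_i}\|=0 .
\end{equation}

\begin{lem}\label{lem:tail}
There is $M\ge1$, depending only on $\kappa$ and $\eps$, such that for all positive integers $T$ and $d$ one can find $k_1$ for which the following statements hold for $0\le t\le T$.
\begin{enumerate}
\item[(a)] If $u,v\in W_{k_1}$ and $v\preceq u$, then $\|v\|_t\le M\|u\|_t$.
\item[(b)] If $u_1,\dots,u_n\in W_{k_1}$ are disjoint and $n\le d$, then
\[
M^{-1}\Big(\sum_j\|u_j\|_t^2\Big)^{1/2}\le\Big\|\sum_ju_j\Big\|_t\le M\Big(\sum_j\|u_j\|_t^2\Big)^{1/2}.
\]
\item[(c)] Every $v\in W_{k_1}$ is the sum of two disjoint pieces $g$ and $h$ with
$\|g\|_T\le M\|v\|_t$ and $\|h\|_t\le M\|v\|_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix $t$, and suppose that the inequality with a constant $D$ fails on every $W_k$. Then there are successive blocks $u^l$ of the basis and vectors $v^l\preceq u^l$ with $\|u^l\|_t=1$ and $\|v^l\|_t\ge D$. Both sequences are bounded by \eqref{eq:lip}, so they are weakly null. After passing to a subsequence, we find intervals $J_1<J_2<\dots$ such that $u^l$ and $v^l$ differ from their restrictions to the fibres in $J_l$ by errors whose norms have an arbitrarily small sum. Take the numbers $\xi_l$ from Lemma~\ref{lem:recover}. They do not exceed $2^{t/2}$, so the total error in the corresponding linear combinations is arbitrarily small as well. Hence
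\[
D\lesssim\Big\|\sum_l\xi_lv^l\Big\|_0\le\kappa\Big\|\sum_l\xi_lu^l\Big\|_0\lesssim\kappa .
\]
Thus (a) holds for all $t\le T$ on some $W_{k_0}$, with a constant which is an absolute multiple of $\kappa$. By continuity it holds on the closure of $W_{k_0}$.

(b) Take $i$ with $d_{i+1}\ge d$. By \eqref{eq:far} and \eqref{eq:lip}, for large $k_1\ge k_0$ we have $\|Q_iu\|_t\le\|u\|_t/2$ for all $u\in W_{k_1}$ and $t\le T$. By Lemma~\ref{lem:euclid}, the span of $u_1,\dots,u_n$ is then $3C$-Euclidean in the norm $\|\cdot\|_t$. The parallelogram law shows that the average of $\|\sum_j\pm u_j\|_t^2$ over all signs is comparable to $\sum_j\|u_j\|_t^2$. It remains to apply (a).

(c) Let $S$ be the basis projection onto the span of $\{e_k:k<k_0\}$, and let $v\in W_{k_1}$ have $\|v\|_0=1$. For $i<i'$ apply Lemma~\ref{lem:split} to $y=(Q_{i'}-Q_i)v$. This gives $y=g'+h'$ with $g',h'\in Y\cap\ker Q_i$ and, by \eqref{eq:lip}, $\|g'\|_0\lesssim2^T$. Put
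\[
g''=g'-Sg',\qquad h''=v-g''=h'+(v-y)+Sg'.
\]
Both vectors belong to the closure of $W_{k_0}$. By \eqref{eq:far}, we can choose first $i$ and then $k_1$, independently of $v$, and finally $i'$, so that $Sg'$ and $v-y$ have norm at most $2^{-T}$ in each of $\|\cdot\|_0,\dots,\|\cdot\|_T$. Since $\|v\|_t\ge2^{-T}$, we conclude that
\[
\|g''\|_T\lesssim\|v\|_t,\qquad\|h''\|_t\lesssim\|v\|_0 .
\]
Let $g$ be the piece of $v$ on the set $\{k:|e_k^*(g'')|\ge|e_k^*(v)|/2\}$, and let $h=v-g$. Then $g\preceq2g''$ and $h\preceq2h''$, so (c) follows from (a) on the closure of $W_{k_0}$.
\end{proof}

\subsection{}
These three properties force $\|\cdot\|_T$ to be dominated by $\|\cdot\|_0$ on a tail of the basis. Fix $T\ge1$, put $\eta=(8M\cdot4^T)^{-1}$, and apply Lemma~\ref{lem:tail} with an integer $d>M^4/\eta^2$. We claim that
\begin{equation}\label{eq:final}
\|u\|_T\le(8M^5+2M^2+1)\,\|u\|_0\qquad\text{for all }u\in W_{k_1}.
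\end{equation}

Let $\|u\|_0=1$. Select disjoint pieces $g_1,g_2,\dots$ of $u$ satisfying
\[
\|g_j\|_0>\frac{\|g_j\|_T}{8M^2}+\eta
\]
for as long as this is possible. If $n\le d$ pieces have been selected, then parts (a) and (b) of Lemma~\ref{lem:tail} give
\[
\eta\sqrt n\le\Big(\sum_{j\le n}\|g_j\|_0^2\Big)^{1/2}\le M^2 .
\]
Hence the selection stops after fewer than $d$ steps, and by (b)
\begin{equation}\label{eq:selected}
\Big\|\sum_jg_j\Big\|_T\le M\cdot8M^2\cdot M^2=8M^5 .
\end{equation}
Every piece $g$ of the remainder $u'=u-\sum_jg_j$ satisfies
\begin{equation}\label{eq:rest}
\|g\|_0\le\frac{\|g\|_T}{8M^2}+\eta .
\end{equation}

Put $\eta_0=0$ and $\eta_t=4\eta_{t-1}+8M\eta$. We prove by induction on $t\le T$ that
\begin{equation}\label{eq:induction}
\|v\|_t\le2M\|v\|_0+\eta_t\qquad\text{for every piece $v$ of $u'$.}
\end{equation}
This is clear for $t=0$. For $t\ge1$ write $v=g+h$ as in Lemma~\ref{lem:tail}(c). We apply \eqref{eq:lip}, the induction hypothesis and \eqref{eq:rest} to $g$, and recall that $\|g\|_T\le M\|v\|_t$:
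\[
\|g\|_t\le2\|g\|_{t-1}\le4M\|g\|_0+2\eta_{t-1}\le\tfrac12\|v\|_t+4M\eta+2\eta_{t-1}.
\]
Since $\|v\|_t\le\|g\|_t+M\|v\|_0$, this proves \eqref{eq:induction}.

By the choice of $\eta$ we have $\eta_T\le1$, so $\|u'\|_T\le2M^2+1$. Together with \eqref{eq:selected} this gives \eqref{eq:final}.

\subsection{}
For $i\ge T$ let $y^i\in Y$ be the vector equal to $f_T=\one_{[1,T]}\in F_i$ on the $i$-th fibre and to zero on the others. By \eqref{eq:fibre} and Lemma~\ref{lem:q},
\[
\|y^i\|_0\approx N_0(f_T),\qquad\|y^i\|_T\approx N_T(f_T).
\]
The sequence $\{y^i\}$ is weakly null, so the distance from $y^i$ to $W_{k_1}$ tends to zero in both norms. Now \eqref{eq:final} and \eqref{eq:N3} imply
\[
T^{\alpha/2}\lesssim8M^5+2M^2+1 .
\]
As $M$ does not depend on $T$, this is false for large $T$. Hence $Y$ has no unconditional basis, and Theorem~\ref{thm:quant} is proved.

\end{document}
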